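\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spin}{\operatorname{Spin}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Small totally geodesic generators for the homology of congruence hyperbolic manifolds}
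\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a sufficiently deep principal congruence cover of a closed arithmetic hyperbolic $n$-manifold of simple type, and let $1\le k<n/3$. We prove that $H_{n-k}(M,\Q)$ is spanned by embedded totally geodesic submanifolds of volume $O(\vol(M)^{(n-k)/n})$. For hypersurfaces we show that this bound is sharp up to the constant. For arbitrary congruence covers we obtain a polynomial bound. This establishes, in these degrees and in every dimension $n\ge4$, the low complexity of homology predicted by Bergeron, \c{S}eng\"un and Venkatesh.

We also show that all infinitesimal conformal and projective deformations of $M$ are linear combinations of bendings of $M$ itself. The main tool is a bound, uniform in the level, for the order of vanishing of the Kudla--Millson theta lift at the cusps.
\end{abstract}

\section{Introduction}
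The homology of a hyperbolic manifold can be very hard to represent by cycles. Brock and Dunfield \cite{BD} constructed closed hyperbolic $3$-manifolds of bounded geometry in which every homologically non-trivial surface has genus exponential in the volume. Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} proposed that, by contrast, the homology of congruence arithmetic manifolds is always represented by cycles of low complexity. In dimension three their precise conjecture asks for surfaces of genus at most $\vol(M)^C$ spanning $H_2(M,\R)$, as $M$ runs over the congruence covers of a fixed manifold. They proved this for classes of base change type, and conditionally for some classes attached to elliptic curves.

In higher dimensions there are natural candidates for the generators. Millson \cite{Mi} showed that totally geodesic hypersurfaces give non-zero classes in arithmetic manifolds of simple type. Bergeron, Millson and M\oe glin \cite{BMM} proved that immersed totally geodesic submanifolds span the homology in codimension $k<n/3$. There are infinitely many such submanifolds, and their theorem does not say which ones are needed. To our knowledge no bound for the volumes of generators was known, nor was it known whether embedded ones suffice. The latter point matters in deformation theory, since one can bend only along an embedded hypersurface (cf.~\cite[Section 1.6, Theorem 1.7]{BMM}). In this paper we answer both questions.

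Let $F\ne\Q$ be a totally real field with ring of integers $\OO$. Let $L$ be a quadratic $\OO$-lattice which has signature $(n,1)$ at one real place and is positive definite at the others. For a non-zero ideal $\n$ let $M_\n=\Gamma(\n)\backslash\Hy^n$ be the principal congruence quotient of level $\n$ (see Section \ref{groups}).

\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $1\le k<n/3$. There is a constant $C=C(L)$ such that, whenever $\Nm\n>C$, the space $H_{n-k}(M_\n,\Q)$ is spanned by closed, connected, embedded, totally geodesic submanifolds of volume at most
\[
C\vol(M_\n)^{(n-k)/n}.
\]
\end{thm}

The exponent is that of the coordinate subtori in a large cubical flat torus. For hypersurfaces it cannot be improved.

\begin{thm}[Theorem \ref{sharp}]\label{intro2}
Let $n\ge4$. There is a constant $c_0=c_0(L)>0$ such that, for every prime ideal $\p$ of large norm, any family of closed immersed totally geodesic hypersurfaces spanning $H_{n-1}(M_\p,\Q)$ has a member of volume at least $c_0\vol(M_\p)^{(n-1)/n}$.
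\end{thm}

From Theorem \ref{intro1} and its version with coefficients we deduce the following.

\begin{cor}[Corollaries \ref{allcovers} and \ref{bending}]\label{intro3}
(1)~Let $M_0$ be a closed congruence hyperbolic $n$-manifold of simple type and let $1\le k<n/3$. There is a constant $C=C(M_0)$ such that, for every congruence cover $M\to M_0$, the space $H_{n-k}(M,\Q)$ is spanned by immersed totally geodesic submanifolds of volume at most $C\vol(M)^C$.\\
(2)~Let $n\ge4$ and let $\Nm\n$ be large. Every infinitesimal deformation of the flat conformal structure, or of the real projective structure, of $M_\n$ is a linear combination of tangent vectors to bending deformations of $M_\n$.
\end{cor}

The proof starts from the theorem of Kudla and Millson \cite{KM} that weighted sums of totally geodesic cycles are the Fourier coefficients of a theta lift. A modular form is determined by its first few coefficients, by an argument going back to Siegel (cf.~\cite[Kapitel I]{Fr}, \cite{St}). The finite dimensionality of spaces of modular forms has been applied to Heegner divisors on orthogonal modular varieties by Bruinier--M\"oller \cite{BM}, Barros--Beri--Flapan--Williams \cite{BBFW} and Barros--He--Kiefer \cite{BHK}.

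Two points give the sharp result here. First, we separate the connected cycles from the weighted sums while raising the level only by a bounded factor. Second, we treat all the theta series of level $\n$ as one vector valued form of level one. It then suffices to use vectors whose norms have size $(\Nm\n)^{1/[F:\Q]}$. This is the square root of the size at which self-intersections can first occur, so the resulting cycles are embedded.

For Theorem \ref{intro2} we prove $b_1(M_\p)\gg\vol(M_\p)^{2/n}$ by a direct geometric argument. The growth of the cohomology coming from theta lifts was determined in $\p$-adic towers by Cossutta and Marshall \cite{CM}, by representation theory.

We should state the limits of our results. The conjecture of \cite{BSV} in dimension three remains open, since totally geodesic surfaces do not span in general. We say nothing about arithmetic manifolds which are not of simple type, and we prove optimality only for $k=1$ and only among totally geodesic cycles. Theorem \ref{intro1} and Corollary \ref{intro3} use \cite{BMM}, and hence Arthur's classification \cite{Ar}, whose last outstanding hypothesis is proved in \cite{HD}. Our result on the span of the special cycles (Theorem \ref{span}) and Theorem \ref{intro2} do not depend on it.

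The paper is organized as follows. Section \ref{notation} fixes notation and recalls the two theorems on special cycles that we need. In Section \ref{local} we study the orbits of $\Gamma(\n)$ on frames and estimate the volumes of the cycles. In Section \ref{generation} we prove Theorem \ref{intro1} and Corollary \ref{intro3}, and in Section \ref{optimal} we prove Theorem \ref{intro2}. The appendix contains a counting lemma used there.

\section{Basic notations}\label{notation}
\subsection{Algebraic groups}\label{groups}
Let $\sigma_1,\dots,\sigma_d$ be the real embeddings of $F$, where $d\ge2$, and let $\A_f$ be the ring of finite adeles of $F$. Let $V$ be an $F$-vector space of dimension $m=n+1$ with a symmetric bilinear form $(\ ,\ )$, of signature $(n,1)$ at $\sigma_1$ and positive definite at the other $\sigma_j$. In particular $V$ is anisotropic. We fix an $\OO$-lattice $L\subset V$ with $(L,L)\subset\OO$, and write $L_v$ and $\hat L$ for its local and adelic completions. We realize $\Hy^n$ as the space of negative lines in $V\otimes_{\sigma_1}\R$.

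Put $G:=\Spin(V)$. For a non-zero ideal $\n\subset\OO$ we put $N:=\Nm\n$ and
\[
K(\n)=\prod_vK_v(\n):=\{g\in G(\A_f)\mid g\hat L=\hat L,\ (g-1)\hat L\subset\n\hat L\}.
\]
Let $\Gamma(\n)$ be the image of $G(F)\cap K(\n)$ in $SO(V)$. A lattice in $SO(V)(F)$ is called a congruence lattice if it contains some $\Gamma(\n)$. The quotients of $\Hy^n$ by torsion-free congruence lattices are the closed congruence manifolds of simple type.

Apart from the base group $\Gamma(\OO)$, we consider only levels with $N>2^d$. Then no root of unity other than $1$ is congruent to $1$ modulo $\n$, so $M_\n:=\Gamma(\n)\backslash\Hy^n$ is a closed oriented manifold. From the orders of the finite orthogonal groups we have
\begin{equation}\label{volM}
\vol(M_\n)\ll N^{n(n+1)/2},\qquad \vol(M_\n)\asymp N^{n(n+1)/2}\ \text{ if $\n$ is prime}.
\end{equation}
Here and below, implied constants never depend on $\n$ or on the cycle considered. By the finiteness of the narrow class group and the unit theorem, every fractional ideal ${\mathfrak a}$ contains a totally positive element all of whose conjugates are $\asymp(\Nm{\mathfrak a})^{1/d}$. We call such an element \emph{balanced}.

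\subsection{Special cycles}\label{cycles}
Throughout the paper we fix integers $k\ge1$ and $\ell\ge0$ with
\[
n\ge2k+2,\qquad \ell=0\ \text{ unless }k=1.
\]
The first condition holds whenever $k<n/3$. Let $E_\ell$ be the space of harmonic tensors in $\Sym^\ell(V\otimes_{\sigma_1}\R)$. Thus $E_0=\R$.

For $x=(x_1,\dots,x_k)\in V^k$ put $Q(x):=\frac12((x_i,x_j))_{i,j}$. We call $x$ a \emph{positive frame} if $Q(x)$ is totally positive definite. The lines orthogonal to such an $x$ form a totally geodesic subspace $\Hy_x\subset\Hy^n$ of codimension $k$, whose normal bundle is oriented by $x$. Let $\Gamma_x$ be the stabilizer of $x$ in $\Gamma(\n)$. The \emph{special cycle} of $x$ is the closed oriented immersed submanifold
\[
C_x:=\Gamma_x\backslash\Hy_x\longrightarrow M_\n .
\]
We denote by $[x]\in H_{n-k}(M_\n,E_\ell)$ its class, where for $\ell>0$ the coefficient is the harmonic projection of $x^{\otimes\ell}$. Another basis of the same subspace gives a non-zero multiple of $[x]$.

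\begin{thm}[{\cite[Theorems 1.5, 1.7, 1.14]{BMM}}]\label{BMM}
If $k<n/3$, the classes $[x]$ of the positive frames span $H_{n-k}(M_\n,E_\ell)$.
\end{thm}

In \cite{BMM} the level is an open compact subgroup of $SO(V)(\A_f)$. The spinor norms of $SO(L)$ form a finite subgroup of $F^\times/F^{\times2}$, and so they are trivial at a sufficiently deep level of that kind. Hence $M_\n$ has a finite cover to which \cite{BMM} applies, and the assertion for $M_\n$ follows by pushing forward.

Let $U$ be the span of a positive frame $x$. We denote by $\Delta(x)\in\Z_{>0}$ the norm of the discriminant ideal of $U\cap L$. As $U\cap L$ need not be free, we fix a finite set ${\mathcal P}$ of $\OO$-lattices in $F^k$ representing all isomorphism classes, and an integer $a\ge1$, such that $\OO^k\subset P\subset a^{-1}\OO^k$ for $P\in{\mathcal P}$. Viewing $x\in V^k$ as a map $F^k\to V$, we put
\[
L(P):=\{x\in V^k\mid xP\subset L\},\qquad\text{so that}\quad aL^k\subset L(P)\subset L^k .
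\]
We call $x$ \emph{$P$-primitive} if $xP=U\cap L$. Every $U$ has a $P$-primitive basis for some $P\in{\mathcal P}$. For such a basis $\Delta(x)\asymp\Nm(\det Q(x))$.

\subsection{Theta lifts}\label{theta}
Let ${\mathfrak h}_k$ be the Siegel upper half space of degree $k$. For $\tau=(\tau_j)\in{\mathfrak h}_k^d$ and $T\in\Sym_k(F)$ we put $\langle T,\tau\rangle:=\sum_j\tr(\sigma_j(T)\tau_j)$. We write $\e(z):=\exp(2\pi\sqrt{-1}z)$, and put $\kappa_1:=m/2+\ell$ and $\kappa_j:=m/2$ for $j>1$.

Let $\nu\in F$ be totally positive. Replacing $(\ ,\ )$ by $\nu(\ ,\ )$ changes neither $G$ nor the special cycles. Let $\omega_\nu$ be the projective Weil representation of $Sp_{2k}(F)$ on the Schwartz space ${\mathcal S}(V(\A_f)^k)$, attached to $\nu(\ ,\ )$ and the standard additive character. It is unitary and commutes with $G(\A_f)$. For a $K(\n)$-invariant $\varphi\in{\mathcal S}(V(\A_f)^k)$ and a totally positive definite $T$ we put
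\[
Z(T,\varphi):=\sum_{x\in\Gamma(\n)\backslash V^k,\ Q(x)=T}\varphi(x)[x],\qquad
\theta_\nu(\tau,\varphi):=\sum_{T}Z(T,\varphi)\,\e(\langle\nu T,\tau\rangle).
\]
The first sum is finite, and the second runs over totally positive definite $T$.

\begin{thm}[Kudla--Millson \cite{KM}, Funke--Millson \cite{FM}]\label{KM}
The series $\theta_\nu(\tau,\varphi)$ converges absolutely to a holomorphic function on ${\mathfrak h}_k^d$ with values in $H_{n-k}(M_\n,E_\ell)\otimes\C$. For $\xi=\left(\begin{smallmatrix}*&*\\ \gamma&\delta\end{smallmatrix}\right)\in Sp_{2k}(F)$ we have
\[
\theta_\nu(\xi\tau,\omega_\nu(\xi)\varphi)=\epsilon_\xi\prod_{j=1}^d\det(\sigma_j(\gamma)\tau_j+\sigma_j(\delta))^{\kappa_j}\cdot\theta_\nu(\tau,\varphi),
\]
where $|\epsilon_\xi|=1$ and $\epsilon_\xi$ does not depend on $\varphi$ or $\tau$.
\end{thm}

For the adelic formulation see also \cite{BMM}. In signature $(p,q)$ the generating series has further terms, indexed by singular $T$, which involve the Euler form. They vanish here because $q=1$ is odd.

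\section{Local theory of frames}\label{local}
\subsection{Orbits of $\Gamma(\n)$}
Put $L^*:=\{x\in V\mid(x,L)\subset\OO\}$ and choose an integer $D\ge1$ with $DL^*\subset L$. The kernel of the local spinor norm is open. We can therefore choose $s\ge1$ such that, at every dyadic place $v$, the elements of $SO(L_v)$ congruent to $1$ modulo $2^s$ have trivial spinor norm. We put
\[
c:=2^{s+1}D^2 .
\]
We call $x\in L_v^k$ \emph{primitive} if its entries are linearly independent modulo the maximal ideal $\p_v$.

\begin{lem}\label{localorbit}
Let $x,y\in L_v^k$ be primitive, with $Q(x)=Q(y)$ and $x\equiv y\bmod c\n L_v^k$. Then $y\in K_v(\n)x$.
\end{lem}
\begin{proof}
Suppose first that $v$ divides $c\n$. Put $w:=(y-x)/2$ and $z:=x+w$. Then $w\in2^sD^2\n L_v^k$, so $z$ is primitive, and there are $z_i^*\in L_v^*$ with $(z_i^*,z_j)=\delta_{ij}$. The equality $Q(z-w)=Q(z+w)$ says that the matrix $((w_i,z_j))$ is alternating. Hence
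\[
X(u):=\sum_i\big((z_i^*,u)w_i-(w_i,u)z_i^*\big)+\sum_{i,j}(w_i,z_j)(z_j^*,u)z_i^*
\]
is a skew-adjoint operator. It satisfies $Xz_j=w_j$ and $XL_v\subset2^sD\n L_v$. The Cayley transform $g:=(1+X)(1-X)^{-1}$ thus lies in $SO(L_v)$, is congruent to $1$ modulo $2^sD\n$, and sends $x=(1-X)z$ to $y=(1+X)z$. Its spinor norm is trivial. For dyadic $v$ this holds by the choice of $s$, and otherwise because $g$ lies in a pro-$p$ group with $p$ odd. So $g$ lifts to $K_v(\n)$.

Suppose next that $v$ does not divide $c\n$. Then $v$ is odd and $L_v$ is unimodular. By Witt's theorem some isometry $\bar g$ of $L_v/\p_vL_v$ sends $\bar x$ to $\bar y$. The span of $\bar x$ lies in a non-degenerate subspace of dimension at most $2k$, whose orthogonal complement has dimension at least $3$. Using isometries of this complement, we may assume that $\bar g$ has trivial determinant and spinor norm. Since $\Spin(L_v)$ is smooth, $\bar g$ lifts to $K_v(\n)$. We may therefore assume $x\equiv y\bmod\p_v$, and the Cayley transform applies again.
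\end{proof}

\begin{prop}\label{globalorbit}
Let $x,y$ be $P$-primitive positive frames with $Q(x)=Q(y)$ and $y\in K(\n)x+c\n\hat L(P)$. Then $y\in\Gamma(\n)x$.
\end{prop}
\begin{proof}
A basis of $P_v$ identifies $L(P)_v$ with $L_v^k$ and makes $x$ and $y$ primitive. By Lemma \ref{localorbit} we have $y=ux$ with $u\in K(\n)$.

By Witt's theorem we also have $y=gx$ with $g\in SO(V)(F)$. The spinor norm of $g$ is positive at $\sigma_2,\dots,\sigma_d$. The space $x^\perp$ has dimension at least $3$ and is indefinite at $\sigma_1$, so every such element of $F^\times$ is a spinor norm from $SO(x^\perp)$ (\cite[101:8]{OM}). We may thus take $g\in G(F)$.

Now $g^{-1}u$ lies in $G_x(\A_f)$, where $G_x=\Spin(x^\perp)$ is the stabilizer of $x$. By strong approximation (\cite[Theorem 7.12]{PR}) we can write $g^{-1}u=hu'$ with $h\in G_x(F)$ and $u'\in K(\n)$. Then $gh\in G(F)\cap K(\n)$ and $ghx=y$.
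\end{proof}

\subsection{Volumes of special cycles}
Put $e:=km-k(k+1)/2$. The following is a uniform version of Siegel's mass formula.

\begin{prop}\label{volume}
For every positive frame $x$ we have
\[
\vol(C_x)\asymp\vol(M_\n)\,\Delta(x)^{(n-k)/2}\,N^{-e}.
\]
\end{prop}
\begin{proof}
We may assume that $x$ is $P$-primitive. Put $T=Q(x)$. The variety $X_T=\{y\mid Q(y)=T\}\simeq G/G_x$ has dimension $e$ and carries the invariant gauge form $dy/dQ$. We fix a gauge form on $G$ and take the quotient gauge form on $G_x$. Let $\mu_v$ be the measure of the orbit $K_v(\n)x\subset X_T(F_v)$. Then $\vol(K_v(\n))=\mu_v\vol(K_v(\n)\cap G_x(F_v))$.

At the real places, the map $y\mapsto yT^{1/2}$ identifies $X_{1}$ with $X_T$ and multiplies the measure by $\Nm(\det T)^{(m-k-1)/2}$. Both $G$ and $G_x$ have Tamagawa number one (\cite{Ko}) and satisfy strong approximation. We therefore have
\[
\vol(C_x)\asymp\vol(M_\n)\,\Nm(\det T)^{(n-k)/2}\prod_{v<\infty}\mu_v .
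\]

It remains to prove $\prod_v\mu_v\asymp N^{-e}$. Passing to a basis of $P_v$ is needed only for $v\mid a$, where it changes $\mu_v$ by a bounded factor. So we may assume that $x\in L_v^k$ is primitive. For an ideal ${\mathfrak a}$ let $Y({\mathfrak a})$ be the set of primitive $y\in L_v^k$ with $Q(y)=Q(x)$ and $y\equiv x\bmod{\mathfrak a}$. By Lemma \ref{localorbit},
\[
Y(c\n)\subset K_v(\n)x\subset Y(\n).
\]

Let $v\mid c$. The map $Q$ is a submersion on the compact set of primitive frames. This set is thus covered by finitely many bi-Lipschitz charts in which $Q$ is a linear projection. Hence $\vol Y({\mathfrak a})\asymp|{\mathfrak a}|_v^e$ uniformly in $x$ and ${\mathfrak a}$, and $\mu_v\asymp|\n|_v^e$.

Let $v\nmid c$, and put $q=\Nm\p_v$. Then the orbit equals $Y(\n)$, and $Q$ is smooth over $\OO_v$ at primitive frames. If $v\mid\n$, Hensel's lemma gives $\mu_v=|\n|_v^e$. If $v\nmid\n$, it shows that $q^e\mu_v$ is the number of linearly independent frames modulo $\p_v$ with the same Gram matrix as $x$. This number is positive, and we estimate it one vector at a time. Given $j\le k-1$ independent vectors, the next one lies on a quadric in an affine space of dimension $m-j$. The quadratic part has rank $r\ge m-2j$, so by Gauss sums the quadric has
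\begin{equation}\label{quadric}
q^{m-j-1}\big(1+O(q^{1-r/2})\big)
\end{equation}
points. At most $q^j$ of them depend linearly on the previous vectors. Since $m-2j\ge5$, we obtain $\mu_v=1+O(q^{-3/2})$, as well as $\mu_v\ge q^{-e}$. The product over $v\nmid c\n$ is therefore $\asymp1$.
\end{proof}

\section{Generation by small cycles}\label{generation}
For $A>0$ we say that a positive frame $x$ is \emph{$A$-small} if
\[
x\in L^k\quad\text{and}\quad\sigma_j((x_i,x_i))\le AN^{1/d}\ \text{ for all }i,j.
\]
The central result of this section is the following.

\begin{thm}\label{span}
There is a constant $A$, independent of $\n$, such that the class of every positive frame in $H_{n-k}(M_\n,E_\ell)$ is a linear combination of classes of $A$-small frames.
\end{thm}

We first prove this for the Fourier coefficients of the theta lift, and then for individual cycles.

\subsection{Order of vanishing of the theta lift}
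\begin{prop}\label{sturm}
There is a constant $A$, independent of $\n$, with the following property. Let $\varphi_0\in{\mathcal S}(V(\A_f)^k)$ be $K(\n)$-invariant, supported in $\hat L^k$, and invariant under translation by $ac\n\hat L^k$. Then every $Z(T,\varphi_0)$ is a linear combination of classes of $A$-small frames.
\end{prop}
\begin{proof}
We begin with the constants. By reduction theory there are a finite set $\Xi\subset Sp_{2k}(F)$ and $\eta>0$ such that
\[
{\mathfrak h}_k^d=\bigcup_{\xi\in\Xi}Sp_{2k}(\OO)\,\xi\,{\mathfrak S},\qquad
{\mathfrak S}:=\{\tau\mid{\rm Im}\,\tau_j\ge\eta1_k\text{ for all }j\}.
\]
Choose $B>0$ such that
\begin{equation}\label{choiceB}
2^{k(\kappa_1+\dots+\kappa_d)/2}\exp(-\pi B\eta)\le1/2 .
\end{equation}
Let $L^\sharp$ be the dual of $L$ for the form $\Tr_{F/\Q}(\ ,\ )$. Choose an integer $b\ge1$ such that $bL^\sharp\subset L$ and $b\xi^{\pm1}$ is integral for all $\xi\in\Xi$. None of these data depends on $\n$. Let $\nu$ be a balanced element of $2ac\n$. We can then choose $A$, independent of $\n$, such that $2b^4B\sigma_j(\nu)\le AN^{1/d}$ for all $j$.

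Let ${\mathcal S}_\nu$ be the finite dimensional space of $K(\n)$-invariant functions supported in $(\nu^{-1}\hat L^\sharp)^k$ and invariant under translation by $\hat L^k$. Since $\nu$ is even, the last two conditions say exactly that the function is fixed by the elements $(w,0)$ of the Heisenberg group with $w\in\hat L\otimes_\OO\OO^{2k}$. The operator $\omega_\nu(\xi)$ conjugates $(w,0)$ to $(\xi w,0)$. We deduce two facts:
\begin{enumerate}
\item[(i)] ${\mathcal S}_\nu$ is stable under $\omega_\nu(Sp_{2k}(\OO))$;
\item[(ii)] for $\xi\in\Xi$, the functions in $\omega_\nu(\xi)^{-1}{\mathcal S}_\nu$ are fixed by $b\hat L\otimes\OO^{2k}$, and hence are supported in $(b^{-2}\nu^{-1}\hat L)^k$.
\end{enumerate}

Let $\lambda$ be a linear form on $H_{n-k}(M_\n,E_\ell)\otimes\C$ which vanishes on the classes of all $A$-small frames. Let $f(\tau)$ be the linear form $\varphi\mapsto\lambda(\theta_\nu(\tau,\varphi))$ on ${\mathcal S}_\nu$. The function $x\mapsto\varphi_0(\nu x)$ belongs to ${\mathcal S}_\nu$, and $[\nu x]=\sigma_1(\nu)^\ell[x]$. It therefore suffices to prove that $f=0$.

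We give ${\mathcal S}_\nu$ the $L^2$-norm and put
\[
h(\tau):=\prod_j\det({\rm Im}\,\tau_j)^{\kappa_j/2},\qquad\Phi(\tau):=h(\tau)\|f(\tau)\|.
\]
By Theorem \ref{KM} and (i), the function $\Phi$ is invariant under $Sp_{2k}(\OO)$. For $\xi\in\Xi$ we likewise have $\Phi(\xi\tau)=h(\tau)\|f_\xi(\tau)\|$, where
\[
f_\xi(\tau):=\lambda\big(\theta_\nu(\tau,\omega_\nu(\xi)^{-1}\,\cdot\,)\big)=\sum_Sa_\xi(S)\,\e(\langle S,\tau\rangle).
\]
Here $S$ runs over the totally positive definite elements of a lattice in $\Sym_k(F)$.

We claim that
\begin{equation}\label{vanish}
a_\xi(S)=0\quad\text{if }\Tr_{F/\Q}\tr S\le B.
\end{equation}
Indeed, let $x$ contribute to such a coefficient, so that $\nu Q(x)=S$. By (ii) we have $y:=b^2\nu x\in L^k$. Moreover $\sigma_j((y_i,y_i))=2b^4\sigma_j(\nu)\sigma_j(S_{ii})\le AN^{1/d}$. Thus $y$ is $A$-small and $\lambda([x])=0$.

Next, $\Phi$ is bounded. For $\tau\in{\mathfrak S}$ we have ${\rm Im}\,\tau_j\ge\frac\eta21_k+\frac12{\rm Im}\,\tau_j$. By absolute convergence at ${\rm Im}\,\tau_j=\frac\eta21_k$, the norm $\|f_\xi(\tau)\|$ is at most a constant times $\sup_S\exp(-\pi\langle S,{\rm Im}\,\tau\rangle)$. The inequality of the means gives
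\[
\langle S,{\rm Im}\,\tau\rangle\ge dk\Big(\Nm(\det S)\prod_j\det{\rm Im}\,\tau_j\Big)^{1/(dk)},
\]
and $\Nm(\det S)$ is bounded below. Hence $\Phi_0:=\sup\Phi$ is finite.

Finally fix $\xi\in\Xi$ and $\tau\in{\mathfrak S}$. By \eqref{vanish}, the function
\[
g(z):=f_\xi\big((\tau_j+z1_k)_j\big)\,\e(-Bz)
\]
is holomorphic and bounded on ${\rm Im}\,z\ge-\eta/2$. On the boundary line we have $|\e(-Bz)|=\exp(-\pi B\eta)$ and ${\rm Im}(\tau_j+z1_k)\ge\frac12{\rm Im}\,\tau_j$. By \eqref{choiceB} this gives $\|g(z)\|\le\frac12\Phi_0h(\tau)^{-1}$ on that line. By the maximum principle for bounded functions on a half plane, the same bound holds at $z=0$. Thus $\Phi(\xi\tau)\le\Phi_0/2$. Taking the supremum over $\xi$ and $\tau$, we get $\Phi_0=0$.
\end{proof}

\subsection{Proof of Theorem \ref{span}}
Let $W$ be the span of the classes of $A$-small frames, with $A$ as in Proposition \ref{sturm}. We prove $[x]\in W$ by induction on the positive integer $\Delta(x)$. We may assume that $x$ is $P$-primitive. Let $\varphi_0$ be the characteristic function of $K(\n)x+c\n\hat L(P)$. Proposition \ref{sturm} applies to it, so $Z(Q(x),\varphi_0)\in W$.

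Let $y$ be a frame occurring in this sum. Then $yP$ is a sublattice of $L$ isometric to $xP$. If $y$ is $P$-primitive, then $y\in\Gamma(\n)x$ by Proposition \ref{globalorbit}. If not, then $yP$ is properly contained in its saturation, and $\Delta(y)<\Delta(x)$. Hence
\[
Z(Q(x),\varphi_0)=[x]+\big(\text{a sum of classes $[y]$ with $\Delta(y)<\Delta(x)$}\big),
\]
and the induction is complete.\qed

\subsection{Embedded generators and their applications}
The next lemma is a quantitative form of the congruence argument by which special cycles are made embedded (cf.~\cite{Mi}).

\begin{lem}\label{collar}
Let $x$ be $A$-small, and let $w\ge0$ satisfy $(4A)^d\cosh(2w)<N$. Then the $w$-neighborhood of $C_x$ in $\Gamma_x\backslash\Hy^n$ embeds in $M_\n$.
\end{lem}
\begin{proof}
Suppose that $z\in\Hy^n$ is within distance $w$ of both $\Hy_x$ and $\gamma\Hy_x$, where $\gamma\in\Gamma(\n)$. We have to show that $y:=\gamma x_i-x_i$ is zero for each $i$. The majorant at $z$ takes the value $(u,u)\cosh(2t)$ on a positive vector $u\in V\otimes_{\sigma_1}\R$, where $t$ is the distance from $z$ to $u^\perp$. The triangle inequality thus gives
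\[
|\sigma_1((y,y))|\le4AN^{1/d}\cosh(2w),\qquad|\sigma_j((y,y))|\le4AN^{1/d}\quad(j>1).
\]
Hence $|\Nm((y,y))|<N^2$. But $y\in\n L$, so $(y,y)\in\n^2$. Therefore $(y,y)=0$, and $y=0$ since $V$ is anisotropic.
\end{proof}

\begin{thm}\label{main}
Let $k<n/3$ and let $N$ be sufficiently large. Then $H_{n-k}(M_\n,E_\ell)$ is spanned by classes $[x]$ for which $C_x$ is embedded and
\[
\vol(C_x)\ll\vol(M_\n)^{(n-k)/n}.
\]
For $\ell=0$ these classes span $H_{n-k}(M_\n,\Q)$.
\end{thm}
\begin{proof}
By Theorems \ref{BMM} and \ref{span}, the classes of $A$-small frames span. Their cycles are embedded for $N>(4A)^d$, by Lemma \ref{collar}. For an $A$-small frame, Hadamard's inequality gives $\Delta(x)\le\Nm(\det2Q(x))\ll N^k$. Proposition \ref{volume} and \eqref{volM} now give
\[
\vol(C_x)\ll\vol(M_\n)N^{k(n-k)/2-e}=\vol(M_\n)N^{-k(n+1)/2}\ll\vol(M_\n)^{1-k/n}.
\]
For $\ell=0$ the classes are rational, and the last assertion follows.
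\end{proof}

\begin{cor}\label{allcovers}
Let $\Gamma_0\subset SO(V)(F)$ be a torsion-free congruence lattice and let $k<n/3$. There is a constant $C$ such that, for every congruence lattice $\Gamma\subset\Gamma_0$, the rational homology of $M=\Gamma\backslash\Hy^n$ in degree $n-k$ is spanned by immersed totally geodesic submanifolds of volume at most $C\vol(M)^C$.
\end{cor}
\begin{proof}
Let $K'\subset K(\OO)$ be the closure of the inverse image of $\Gamma\cap\Gamma(\OO)$ in $G(F)$. Its index $i$ is $O(\vol(M))$. Fix a faithful integral representation of the simply connected group $G$. By Lubotzky's comparison of level and index (\cite{Lu}, \cite[Section 6.1]{LS}), the group $K'$ contains the corresponding principal congruence subgroup of some level $\n_0$ with $\Nm\n_0\ll i^{O(1)}$. Since $K'$ contains some $K({\mathfrak m})$, it also contains the center of $G(\A_f)$. Hence it contains $K(\n)$, where $\n$ is a fixed multiple of $\n_0$.

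Thus $M_\n$ covers $M$, and $\vol(M_\n)\ll\vol(M)^{O(1)}$ by \eqref{volM}. We may assume that $N$ is large. A finite covering is surjective on rational homology, so Theorem \ref{main} gives the assertion.
\end{proof}

The volume of a closed hyperbolic manifold is proportional to its simplicial volume. Corollary \ref{allcovers} therefore also bounds the Gromov norms of the generators, which is the analogue of the genus bound in \cite{BSV}.

The spaces of infinitesimal deformations of the flat conformal structure and of the real projective structure of $M_\n$ are $H^1(\Gamma(\n),E_1)$ and $H^1(\Gamma(\n),E_2)$ respectively (cf.~\cite{JM}).

\begin{cor}\label{bending}
Let $n\ge4$ and let $N$ be sufficiently large. Then $H^1(\Gamma(\n),E_1)$ and $H^1(\Gamma(\n),E_2)$ are spanned by tangent vectors to bending deformations of $M_\n$.
\end{cor}
\begin{proof}
An embedded hypersurface $C_x$ is two-sided, so $M_\n$ can be bent along it. By \cite[Theorem 5.1]{JM} the tangent vector to the bending is, up to a non-zero scalar, Poincar\'e dual to $[x]$, with $\ell=1$ in the conformal case and $\ell=2$ in the projective case. Now apply Theorem \ref{main} with $k=1$.
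\end{proof}

\section{Optimality for hypersurfaces}\label{optimal}
In this section $k=1$, $\ell=0$, $n\ge4$, and $\n=\p$ is a prime ideal of large norm $N$. We write $M=M_\p$ and $R:=N^{1/(2d)}$. By the Borel density theorem, every closed connected immersed totally geodesic hypersurface of $M$ covers some $C_x$.

\begin{thm}\label{sharp}
Any family of special cycles spanning $H_{n-1}(M,\Q)$ has a member of volume $\gg\vol(M)^{(n-1)/n}$.
\end{thm}

The proof compares the number of cycles of small volume with the following bound.

\begin{prop}\label{betti}
We have $b_1(M)\gg N^{m}$.
\end{prop}

\subsection{Proof of Proposition \ref{betti}}
Fix a small $\varepsilon>0$. Let ${\mathcal X}$ be the set of $x\in L$ such that $Fx\cap L=\OO x$ and
\[
\varepsilon R^2<\sigma_j((x,x))<2\varepsilon R^2\quad\text{for all }j.
\]
It is stable under $\Gamma(\OO)$. By Lemma \ref{collar}, the hypersurfaces $C_x$ with $x\in{\mathcal X}$ have embedded collars whose width tends to infinity with $N$. Let $t$ be the signed distance to $C_x$. The volume element of the collar is $\cosh^{n-1}t\,dt\,d\!\vol_{C_x}$. Fix a smooth function $\chi$ supported in $[-1,1]$ with $\int\chi=1$. Put $\alpha_x:=\chi(t)dt$, a closed form on $M$, and let $\eta_x$ be its harmonic projection.

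\begin{lem}\label{harmonic}
We have $\|\eta_x\|^2\gg\vol(C_x)$ for $x\in{\mathcal X}$.
\end{lem}
\begin{proof}
Write $\alpha_x=\eta_x+df$ with $f$ of mean zero. By Burger and Sarnak \cite{BS}, the first non-zero Laplace eigenvalue of $M$ is bounded below independently of $\p$. Hence $\|f\|\ll\|df\|\le\|\alpha_x\|\ll\vol(C_x)^{1/2}$.

Let $w\ge1$, and let $\rho$ be a cutoff function with $\rho=1$ on $[-w,w]$, $\rho=0$ outside $[-w-1,w+1]$ and $|\rho'|\le2$. Put $\beta:=\rho(t)\cosh^{1-n}t\,dt$. Then
\[
\langle\alpha_x,\beta\rangle=\vol(C_x),\qquad\|\beta\|^2\ll\vol(C_x),\qquad\|d^*\beta\|^2\ll\exp(-(n-1)w)\vol(C_x).
\]
For a large fixed $w$ we therefore have $|\langle df,\beta\rangle|=|\langle f,d^*\beta\rangle|\le\frac12\vol(C_x)$. Thus $\langle\eta_x,\beta\rangle\ge\frac12\vol(C_x)$, and the Cauchy--Schwarz inequality gives the lemma.
\end{proof}

Consider the operator ${\mathcal K}:=\sum_{x\in\Gamma(\p)\backslash{\mathcal X}}\langle\,\cdot\,,\alpha_x\rangle\alpha_x$ on square integrable $1$-forms, and let $\Pi$ be the harmonic projection. With the Hilbert--Schmidt norm we have
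\begin{equation}\label{HS}
\sum_{x\in\Gamma(\p)\backslash{\mathcal X}}\|\eta_x\|^2=\tr(\Pi{\mathcal K})\le b_1(M)^{1/2}\|{\mathcal K}\|_{HS}.
\end{equation}

For $z\in\Hy^n$ let ${\mathcal X}_z$ be the set of $x\in{\mathcal X}$ such that $\Hy_x$ is within distance $1$ of $z$. Fix a compact set $\Omega$ with $\Gamma(\OO)\Omega=\Hy^n$. For $z\in\Omega$, the set ${\mathcal X}_z$ contains all primitive lattice points in the $R$-fold dilate of one of finitely many fixed balls in $V\otimes_\Q\R$. Primitive vectors have positive density, so $\#{\mathcal X}_z\gg R^{dm}=N^{m/2}$. By invariance this holds for all $z$. Unfolding the collars and using Lemma \ref{harmonic}, we obtain
\begin{equation}\label{lower}
\sum_x\|\eta_x\|^2\gg\sum_x\vol(C_x)\gg\int_M\#{\mathcal X}_z\,dz\gg\vol(M)N^{m/2}.
\end{equation}
In view of \eqref{HS} and \eqref{lower}, the proposition is a consequence of the next lemma.

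\begin{lem}
We have $\|{\mathcal K}\|_{HS}\ll\vol(M)$.
\end{lem}
\begin{proof}
Put $\bar G:=\Gamma(\OO)/\Gamma(\p)$, so that $|\bar G|\asymp\vol(M)$. By strong approximation, $\bar G$ has index $4$ in the orthogonal group of $L/\p L$. Put ${\mathcal B}:=\bigcup_{z\in\Omega}{\mathcal X}_z$, and for $g\in\bar G$ put
\[
r(g):=\#\{(x,x')\in{\mathcal B}^2\mid x\equiv gx'\bmod\p L\}.
\]
Vectors in the same $\Gamma(\p)$-orbit are congruent modulo $\p$. So for $\gamma,\gamma'\in\Gamma(\OO)$ the integral kernel of ${\mathcal K}$ is $O(r(\gamma^{-1}\gamma'))$ on $\gamma\Omega\times\gamma'\Omega$. Hence $\|{\mathcal K}\|_{HS}^2\ll|\bar G|\sum_gr(g)^2$, and it suffices to prove $\sum_gr(g)^2\ll|\bar G|$.

This sum counts the tuples $(g,x_1,x_2,x_1',x_2')\in\bar G\times{\mathcal B}^4$ with $x_i\equiv gx_i'$. By Witt's theorem and \eqref{quadric}, the $\bar G$-orbit of a non-zero vector modulo $\p$ has $\gg N^{m-1}$ elements. Likewise the orbit of an independent pair has $\gg N^{2m-3}$ elements.

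Suppose that $x_1,x_2$ are independent modulo $\p$. The two pairs have congruent Gram matrices, so there are $O(N^{2m-3})$ quadruples by Lemma \ref{count}. Each of them admits $O(|\bar G|N^{3-2m})$ elements $g$. These tuples contribute $O(|\bar G|)$.

Suppose that $x_1,x_2$ are dependent modulo $\p$. Their coordinates in a fixed free lattice containing $L$ have conjugates $O(\varepsilon^{1/2}R)$. For small $\varepsilon$ the $2\times2$ minors thus have norm less than $N$ in absolute value, and so they vanish. Hence $x_2$ is a unit multiple of $x_1$, and the definition of ${\mathcal X}$ leaves $O(1)$ choices for the unit. The same holds for $x_2'$ and $x_1'$. By Lemma \ref{count} there are $O(N^{m-1})$ pairs $(x_1,x_1')$, and each admits $O(|\bar G|N^{1-m})$ elements $g$. These tuples also contribute $O(|\bar G|)$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
We count the special hypersurfaces with $\Delta(x)\le Y$. We may take $x$ to be $P$-primitive for some $P\in{\mathcal P}$. Then $(x,x)$ is an element of $\OO$ of norm $O(Y)$. After multiplying $x$ by a unit, it takes one of $O(Y)$ values. Given $P$ and $(x,x)$, Proposition \ref{globalorbit} shows that the $\Gamma(\p)$-orbit of $x$ is determined by the class of $x$ modulo $c\p L(P)$. There are $O(N^{m-1})$ classes with the prescribed norm. So there are $O(YN^{m-1})$ such hypersurfaces.

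If they span $H_{n-1}(M,\Q)$, Proposition \ref{betti} forces $Y\gg N$. Any spanning family therefore contains a cycle with $\Delta(x)\gg N$. Since $e=n$ for $k=1$, Proposition \ref{volume} and \eqref{volM} give
\[
\vol(C_x)\gg\vol(M)N^{(n-1)/2-n}=\vol(M)N^{-(n+1)/2}\asymp\vol(M)^{(n-1)/n}.
\]
This proves the theorem.\qed

\section{Appendix: Frames with congruent Gram matrices}
We keep the notation $N=\Nm\p$ and $R=N^{1/(2d)}$, with $N$ large. We fix a norm $|\cdot|$ on $V\otimes_\Q\R$, and recall that $m\ge5$.

\begin{lem}\label{count}
Let $g\in\{1,2\}$. The number of pairs $(x,x')\in L^g\times L^g$ with $|x_i|,|x_i'|\ll R$ and $Q(x)\equiv Q(x')\bmod\p$ is $O(N^{gm-g(g+1)/2})$.
\end{lem}
\begin{proof}
Enlarging $L$ and scaling the form, we may assume that $L=\OO^m$ with a diagonal form whose entries $a_i\in\OO$ are prime to $\p$. Let $s_i,y_i\in\OO^g$ be the $i$-th rows of $x+x'$ and $x-x'$, written as columns. Their entries have conjugates $O(R)$, and the congruence becomes $\sum_ia_i(s_i{}^ty_i+y_i{}^ts_i)\equiv0\bmod\p$.

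Let ${\mathfrak d}$ be the different of $F$, and let $\mu$ be a balanced element of $\p^{-1}{\mathfrak d}^{-1}$. Then $\psi(t):=\e(\Tr\mu t)$ is a non-trivial character of $\OO/\p$. The congruence is detected by
\[
N^{-g(g+1)/2}\sum_{u\in\Sym_g(\OO/\p)}\psi\Big(\sum_ia_i\,{}^ts_iuy_i\Big).
\]
We majorize the size condition on each entry $s$ of $s_i$ by $W(s/R)$. Here $W\ge0$ is a fixed Schwartz function on $F\otimes_\Q\R$ whose Fourier transform has compact support. By Poisson summation, $\sum_{s\in\OO}W(s/R)\psi(st)$ is $O(R^d)$. It vanishes unless some $l\in{\mathfrak d}^{-1}$ makes all conjugates of $t-l/\mu$ of size $O(R)$. The ideal $\mu\p{\mathfrak d}$ has bounded norm, so it divides a fixed integer $b$. Thus the sum vanishes unless $bt$ is congruent modulo $\p$ to an integer whose conjugates are $O(R)$.

For $u\in\Sym_g(\OO/\p)$ put
\[
\Lambda_u:=\{(y,z)\in\OO^{2g}\mid z\equiv uy\bmod\p\}.
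\]
Let $\nu(u)$ be the number of points of $\Lambda_u$ in the ball of radius $CR$, for a large constant $C$. We have bounded our count by a constant times $N^{gm/2-g(g+1)/2}\sum_u\prod_i\nu(ba_iu)$. By H\"older's inequality it remains to prove
\begin{equation}\label{moment}
\sum_u\nu(u)^m\ll N^{gm/2}.
\end{equation}

By the pigeonhole principle we may replace the radius $CR$ by $\delta R$, for a small fixed $\delta$. The symplectic product of two points of $\Lambda_u$ lies in $\p$. For points in the small ball its norm is less than $N$ in absolute value, so it is zero. These points therefore span an isotropic subspace $U\subset F^{2g}$, of dimension $r\le g\le2$.

Choose $r$ independent points among them. A non-zero $r\times r$ minor has norm less than $N$ in absolute value, so they remain independent modulo $\p$. Hence $U\cap\OO^{2g}\subset\Lambda_u$. For a given $U$ this leaves at most $N^{(g-r)(g-r+1)/2}$ choices of $u$.

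Let $H(U)$ be the covolume of $U\cap\OO^{2g}$ in $U\otimes_\Q\R$. This lattice has $dr$ independent vectors of length $O(R)$, so $\nu(u)\ll R^{dr}/H(U)$. By Schmidt \cite[Theorems 1 and 3]{Sc}, the number of subspaces of $F^{2g}$ with $H(U)\le X$ is $O(X^{2g})$. Since $m>4\ge2g$, the series $\sum_UH(U)^{-m}$ converges. We conclude that
\[
\sum_u\nu(u)^m\ll\sum_{r=0}^gN^{(g-r)(g-r+1)/2+rm/2}\ll N^{gm/2},
\]
which is \eqref{moment}.
\end{proof}

\end{document}
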